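\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bV}{\mathbf V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Uch}{\operatorname{Uch}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GO}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\tw}[1]{{}^{#1}\!}
\let\eps=\epsilon

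\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}

\begin{document}

\title{Dade's Conjecture in Good Defining Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Dade's conjecture on the number of characters of each height for the
finite groups of Lie type in their defining characteristic, whenever that
characteristic is odd and good.
\end{abstract}

\keywords{Dade's conjecture, heights of characters, groups of Lie type}
\subjclass[2020]{20C20, 20C33}

\maketitle

\section{Introduction}

Brauer's Height Zero Conjecture decides whether a $p$-block contains characters
of positive height. One direction was established in \cite{KM13}. Malle and
Navarro \cite{MN21} obtained the converse for principal blocks, and the general
case followed in \cite{Ru25,MNST}. The question behind it, how many characters
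of each height a block has, is the subject of Dade's conjecture \cite{Da92}
from 1992. Say that $\chi\in\Irr(G)$ has defect $d$ if $|G|_p=p^d\chi(1)_p$.
If $\mathbf O_p(G)=1$ and $B$ is a block of positive defect, then Dade predicts
that
$$\sum_\sigma(-1)^{|\sigma|}\,k(\mathbf N_G(\sigma),B,d)=0
  \qquad\text{for all }d.$$
Here $\sigma$ runs over the classes of radical $p$-chains, and $k$ counts the
characters of defect $d$ in the blocks inducing to $B$. Summing over $d$ gives
the Kn\"orr--Robinson form \cite{KR89} of Alperin's weight conjecture, of which
a proof was recently announced \cite{OAI}. That identity does not separate the
heights.
\medskip

Alperin's conjecture was modelled on groups of Lie type in characteristic $p$,
where the normalisers of chains are the parabolic subgroups. Dade's conjecture
has remained open even for these groups, since no classification of the
characters of parabolic subgroups is available. It has been treated for linear
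and unitary groups by Olsson--Uno, Sukizaki, Ku and Bird
\cite{OU96,Su99,Ku99,Bi}, and for some families of small rank by means of
character tables (see, for instance, \cite{Hu05,AHH}). We deal with all types.

\begin{thmA}
 Let $\bG$ be a simple algebraic group of simply connected type in odd good
 characteristic $p$, with a Frobenius map $F$. Then Dade's conjecture holds for
 all $p$-blocks of $G=\bG^F$ and of its central quotients.
\end{thmA}

This covers the classical groups, including the spin groups, for all odd $p$,
and every simple group of Lie type in characteristic $p\ge7$.
\medskip

We never determine the characters of parabolic subgroups. In
Section~\ref{sec:red} we show, uniformly in the type, that almost all of them
cancel. What survives is one term for each nilpotent orbit, and that term is the
alternating sum for the reductive centraliser of the orbit. By induction,
Theorem~A becomes an identity between Lusztig's classification of characters and
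the classification of nilpotent orbits. We prove this identity in
Sections~\ref{sec:A}--\ref{sec:exc}.

The cancellation uses three ideas from elsewhere: the filtrations of Moy and
Prasad \cite{MP94}, Kawanaka's construction of generalised Gelfand--Graev
representations \cite{Ka86}, and the deformation of gradings which Gomez,
Gourevitch and Sahi \cite{GGS} apply to Whittaker models.

We do not treat $p=2$ or bad primes. Nor do we verify the stronger inductive
condition that Sp\"ath's reduction \cite{Sp17} requires for arbitrary finite
groups.

\section{Reduction to Levi Subgroups}   \label{sec:red}

Throughout, $q$ is a power of the odd prime $p$. In this section $\bG$ is an
algebraic group over $\FF_q$ with $\bG^\circ$ reductive, $F$ is its Frobenius
map and $\fg$ its Lie algebra. Put $L=\mathbf O^{p'}(\bG^{\circ F})$. We call
$H$ \emph{admissible} if $L\le H\le\bG^F$ and $p\nmid|H:L|$.

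A \emph{real cocharacter} is an element $x\in Y(\bS)\otimes\RR$ for some split
torus $\bS$. We write $\bS_x$ for the smallest such torus, and
$\fg=\bigoplus_r\fg_{x,r}$ for the grading defined by $x$. Let $U_{x,r}$ (for
$r>0$) and $U_{x,r+}$ (for $r\ge0$) be the groups of rational points of the
unipotent groups belonging to the roots with $\alpha(x)\ge r$ and
$\alpha(x)>r$, respectively. Set
$$U_x=U_{x,0+},\qquad M_x=\mathbf C_H(\bS_x),\qquad P_x=M_xU_x.$$
Then $U_{x,r}/U_{x,r+}\cong\fg_{x,r}^F$ as $M_x$-modules, and commutators
correspond to Lie brackets.

Let $\cD(H)$ be the set of $H$-classes of pairs $(x,\chi)$ with
$\chi\in\Irr(P_x)$. From now on the defect $d$ is normalised by
$|P_x|_p=q^d\chi(1)_p$. Let $\cE(H)\subseteq\cD(H)$ be the subset where
$U_x\le\ker\chi$, and $\cD_0(H)$ the subset where $d=0$. On $\cD_0(H)$ the
cocharacter $x$ is central in $\bG^\circ$ and $\chi$ lies over the Steinberg
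character of $L$. The latter extends canonically to $H$, so these $\chi$
correspond to $\Irr(M_x/L)$.

Let $\Gamma$ be a finite group acting on $\cD(H)$ through conjugation by
elements of $\mathbf N_{\bG^F}(H)$ and multiplication by linear characters of
$H/L$. Field automorphisms are included, by restriction of scalars. Let
$z\in\mathbf Z(H)$ be a $p'$-element centralising $\bG^\circ$. Each of our sets
$\cY$ is a finite union of open polyhedral cells, and we put
$$\kappa(\cY;\Gamma)=\sum_c(-1)^{\dim c}\,\frac{\chi(z)}{\chi(1)}\,X^{d},$$
where $c$ runs over the cells of a decomposition of the fixed set $\cY^\Gamma$
on which the summand is constant. This is an integral for the Euler
characteristic with compact supports, so it can be computed fibre by fibre. We
suppress $z$ from the notation, and write $\kappa(\cY;a)$ if
$\Gamma=\langle a\rangle$. By Fourier inversion, varying $z$ is equivalent to
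prescribing central characters.

We call $(H,\Gamma)$ \emph{balanced} if
$\kappa(\cD(H);\Gamma)=\kappa(\cD_0(H);\Gamma)$ for all $z$, and we call $H$
balanced if $(H,1)$ is. For $G$ as in Theorem~A, with relative simple roots $S$,
$$\kappa(\cD(G);1)=\sum_{J\subseteq S}(-1)^{|S\setminus J|}
  \sum_{\chi\in\Irr(P_J)}\frac{\chi(z)}{\chi(1)}X^{d}.$$
The blocks of $G$ of positive defect correspond to $\Irr(\mathbf Z(G))$ by
\cite{Hum}, and by the Borel--Tits theorem Dade's sum reduces to the sum over
the $P_J$ (see \cite{KR89,OU96}). So \emph{Theorem~A asserts that $G$ is
balanced}.
\medskip

Assume now that $p$ is good for $\bG^\circ$, that $p$ does not divide the order
of the fundamental group of $[\bG^\circ,\bG^\circ]$, and that $\fg$ has a
non-degenerate $\bG$-invariant symmetric form $(\,,)$ over $\FF_q$. In type $A$
we meet these conditions by working inside $\GL_n$. We recall the following from
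\cite[\S5]{Ja04}. Let $e\in\fg^F$ be nilpotent, and let $\mathcal A(e)$ be the
set of inverses of the cocharacters associated with $e$. The unipotent radical
$\bN$ of $\mathbf C_\bG(e)$ acts simply transitively on $\mathcal A(e)$. For an
$F$-stable $h\in\mathcal A(e)$ we have $e\in\fg_{h,-2}$ and
$\mathbf C_\bG(e)=\bR_e\ltimes\bN$, where $\bR_e=\mathbf C_\bG(e,h)$ has
reductive identity component. The weights of $h$ on $\bN$ are negative,
$\operatorname{ad}e\colon\fg_{h,i}\to\fg_{h,i-2}$ is surjective for $i\le1$, and
the orbit of $e$ has dimension
$2n(e)=\dim\fg-\dim\fg_{h,0}-\dim\fg_{h,1}$. Put $R_e=H\cap\bR_e$.

\begin{thm}   \label{thm:red}
 In this situation,
 $$\kappa(\cE(H);\Gamma)=\sum_eX^{n(e)}\,\kappa(\cD(R_e);\Gamma),$$
 where $e$ runs over the $\Gamma$-stable $H$-classes of nilpotent elements of
 $\fg^F$.
\end{thm}

\begin{proof}
All bijections below are canonical and preserve central characters, so we may
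ignore $\Gamma$ and $z$. As $R_0=H$, we must show that
$\cD(H)\setminus\cE(H)$ contributes the negative of the sum over $e\ne0$.

If $\chi$ is non-trivial on $U_x$, call the largest $r$ with
$U_{x,r}\not\le\ker\chi$ the depth of $(x,\chi)$. Rescaling $x$ rescales the
depth. Hence $\cD(H)\setminus\cE(H)\cong\mathcal S\times\RR_{>0}$, where
$\mathcal S$ consists of the classes of depth~$2$, and this set contributes
$-\kappa(\mathcal S)$.

Fix a non-trivial character $\psi$ of $(\FF_q,+)$. The characters of
$U_{x,2}/U_{x,2+}$ are the $\psi_e=\psi((e,\cdot))$ with $e\in\fg_{x,-2}^F$. The
stabiliser of $\psi_e$ in $P_x$ is $I(x)=\mathbf C_{M_x}(e)U_x$. Clifford
correspondence preserves defects, so $\mathcal S$ is the set of classes of
triples $(x,e,\xi)$ with $e\ne0$ and $\xi\in\Irr(I(x)|\psi_e)$.

Here $e$ is nilpotent. By its minimality, $\bS_x$ acts on $\fg_{x,-2}$ by a
single character, so it acts on $\mathcal A(e)$. Since the maximal tori of
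$\bS_x\bN$ are conjugate, it has fixed points there. They form a torsor under
the connected group $\mathbf C_\bN(\bS_x)$. Thus some $F$-stable
$h\in\mathcal A(e)$ commutes with $\bS_x$, and it is unique up to
$\mathbf C_\bN(\bS_x)^F$. Now $\nu=x-h$ is a real cocharacter of $\bR_e$.
Conversely $e\in\fg_{h+\nu,-2}$ for every such $\nu$. So $\kappa(\mathcal S)$ is
the sum over $e\ne0$ of the integral, over the $R_e$-classes of $\nu$, of
$$f(\nu)=\sum_{\xi\in\Irr(I(h+\nu)|\psi_e)}X^{d(\xi)}.$$

Fix $\nu\ne0$ and $t\ge0$. Let $x=h+t\nu$ and $x'=x+\varepsilon\nu$, with
$\varepsilon>0$ small. Let $\bV$ be the unipotent group belonging to the roots
with $\alpha(x)=0$ and $\alpha(\nu)>0$, and let $C=\mathbf C_{R_e}(\bS_\nu)$.
Then
$$I(x')=C\,\bV^FU_x,\qquad U_{x,2+}\le U_{x',2}\le U_{x,2}.$$
The characters of $U_{x,2}$ extending $\psi_e|_{U_{x',2}}$ are the $\psi_{e'}$
with $e'\in e+\mathfrak a^F$, where $\mathfrak a$ is the part of $\fg_{x,-2}$ of
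positive $\nu$-weight. The weights of $h$ on $\operatorname{Lie}\bV$ are at
most~$0$, so $[\operatorname{Lie}\bV,e]=\mathfrak a$. The $\bV$-orbit of $e$ is
therefore open in $e+\mathfrak a$, and it is closed as $\bV$ is unipotent. The
stabiliser is connected, because a cocharacter of $\bS_\nu$ contracts it. By
Lang's theorem $\bV^F$ is transitive on $e+\mathfrak a^F$. Hence induction is a
defect preserving bijection
\begin{equation}   \label{eq:step}
 \Irr\bigl(C\,\mathbf C_\bV(e)^FU_x\bigm|\psi_e\bigr)\longrightarrow
 \Irr(I(x')|\psi_e),
\end{equation}
where on the left $\psi_e$ is a character of $U_{x,2}$.

If $t>0$, then $\mathbf C_{R_e}(\bS_x)=C$ and
$\mathbf C_\bN(\bS_x)=\mathbf C_\bV(e)$. So the group on the left of
\eqref{eq:step} is $I(x)$. This shows that the step function
$t\mapsto f(t\nu)$ is continuous from the right on $(0,\infty)$. Intervals
$[a,b)$ and $[a,\infty)$ have Euler characteristic zero. The integral is thus
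unchanged if we replace $f(\nu)$ by $\lim_{t\to0+}f(t\nu)$.

We find this limit by taking $t=0$. The group on the left of \eqref{eq:step} is
then $Q_\nu U_h$, where $Q_\nu$ is the subgroup $P_\nu$ formed in $R_e$. For
$\nu=0$ we also have $I(h)=Q_0U_h$. The form $(e,[\cdot,\cdot])$ on $\fg_{h,1}$
is non-degenerate. So $U_h/\ker\psi_e$ is a Heisenberg group, with a unique
irreducible character over $\psi_e$, of degree $q^{\dim\fg_{h,1}/2}$. The
element $h(-1)$ inverts $\fg_{h,1}$ and commutes with $R_e$. Hence $R_e$ acts
through the symplectic group centralising this involution, and the Weil
representation provides a canonical extension of our character to $R_eU_h$. By
Gallagher's theorem $\Irr(Q_\nu U_h|\psi_e)$ is in bijection with
$\Irr(Q_\nu)$. The defects differ by
$\sum_{i\ge1}\dim\fg_{h,i}-\frac12\dim\fg_{h,1}=n(e)$. So $e$ contributes
$X^{n(e)}\kappa(\cD(R_e))$ to $\kappa(\mathcal S)$.
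\end{proof}

Let $\cW(H)=\bigsqcup_e\cD_0(R_e)$, where the points belonging to $e$ are given
defect $n(e)$. By Theorem~\ref{thm:red}, \emph{the pair $(H,\Gamma)$ is balanced
if all $(R_e,\Gamma)$ with $e\ne0$ are, and}
\begin{equation}   \tag{$*$}
 \kappa(\cE(H);\Gamma)=\kappa(\cW(H);\Gamma).
\end{equation}
When checking $(*)$ we divide by $X^N$, with $N$ the number of positive roots,
and put $y=X^{-1}$. A character with $\chi(1)_p=q^a$ then counts as $y^a$. The
class of $e$ carries the factor $y^{b(e)}$, where $b(e)=N-n(e)$.
\medskip

We need two tools from Clifford theory. Let $H\unlhd\tilde H$ be admissible with
cyclic quotient, let $T=\Irr(\tilde H/H)$, and let $\cY$ be one of
$\cD,\cE,\cW$. The $\tilde H$-orbits on $\cY(H)$ correspond to the $T$-orbits on
$\cY(\tilde H)$. The orbit below $w\in\cY(\tilde H)$ has permutation character
$\sum_{\eta\in T_w}\eta$. Let $a$ act on both sets. Taking traces on these
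permutation modules gives
\begin{equation}   \label{eq:cliff}
 \kappa(\cY(H);a)=\frac1{|T|}\sum_{\mu\in T}\sum_{\eta\in T^a}
 \kappa(\cY(\tilde H);a\mu|\eta).
\end{equation}
Here $\kappa(\,\cdot\,;a|\eta)$ is the integral over the points $w$ fixed by $a$
and $\eta$, with an extra weight $c_w$, the eigenvalue of $a$ on the
$\eta$-eigenline. This weight is the commutator of the operators intertwining
$w$ with its two twists. So it is multiplicative in direct products. Replacing
$a$ by $ag$, with $g\in\tilde H$, multiplies it by $\eta(g)^{\pm1}$. Hence
$\kappa(\cY(\tilde H);a|\eta)$ is in turn a linear combination of the
$\kappa(\cY(\ker\eta);ag)$. In particular Theorem~\ref{thm:red} applies to it.

In the other direction, if $|\tilde H:H|=\ell$ is prime, then
\begin{equation}   \label{eq:up}
 \ell\,\kappa(\cD(\tilde H);1)
 =\kappa(\cD(H);1)+(\ell^2-1)\,\kappa(\cD(H);\tilde H/H).
\end{equation}

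\begin{lem}   \label{lem:factors}
 Let $H$ be admissible, and let $L_1,\dots,L_r$ be the groups of rational points
 of the simply connected covers of the $\FF_q$-simple factors of $\bG^\circ$.
 Suppose that each abelian subgroup $\Gamma\le\Out(L_i)$ induced by $H$ is
 cyclic, with $(L_i,\Gamma)$ balanced. Then $H$ is balanced.
\end{lem}

\begin{proof}
Let $K=L\langle z\rangle$ and $A=H/K$. A point $w\in\cD(K)$ consists of a
central real cocharacter, a character of $\langle z\rangle$, and points
$w_i\in\cD(L_i)$, subject to a condition on central characters. Let $c_w(a,b)$
be the commutator pairing of its obstruction class in
$H^2(A_w,\mathbb C^\times)$. Counting projective representations, we find that
$|A|\,\kappa(\cD(H);1)$ is the sum, over the commuting pairs $a,b\in A$, of the
integral over $\cD(K)^{\langle a,b\rangle}$ with the extra weight $c_w(a,b)$.

Fix $a,b$. The stabiliser of $L_i$ in $\langle a,b\rangle$ has cyclic image
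$\Gamma_i$ in $\Out(L_i)$. Let $\mathbb Z$ act on $L_i$ through a lift of a
generator. The character of $w_i$ extends to its stabiliser in
$L_i\rtimes\mathbb Z$. We may normalise the extension so that the centraliser of
$L_i$ acts by scalars depending only on the central character of $w_i$. Tensor
induction extends the product of these characters to the relevant wreath
products. Pulling back to $H$ (compare \cite[Ch.~10]{Na18}), we see that
$c_w(a,b)$ depends only on the central characters. So the integral is a linear
combination of products of terms $\kappa(\cD(L_i);\Gamma_i)$, one for each
$\langle a,b\rangle$-orbit of factors, with $X$ replaced by a power. It is
therefore constant in $X$.
\end{proof}

\section{Linear and Unitary Groups}   \label{sec:A}

We begin with a description of $\cE$ that will also serve for the exceptional
groups. Let $C$ be a coset of a torus, $V_C$ the real cocharacter space of that
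torus, and $N_C$ a finite group of affine transformations of $C$. Put
$[C]=(C\times V_C)/N_C$. We assume that $F$ and $\Gamma$ act affinely on $C$ and
normalise $N_C$. On $V_C$ we let $F$ act through its part of finite order.

\begin{lem}   \label{lem:refl}
 Suppose that $N_C$ contains a reflection group which fixes a point of $C$ but
 no non-zero vector of $V_C$. Then the set of points of $[C]$ fixed by $F$ and
 $\Gamma$ has Euler characteristic~$1$.
\end{lem}

\begin{proof}
Lift $N_C$ to a crystallographic group. Its reflections generate a normal affine
Weyl group. So $[C]$ is the quotient of $(\bT_0\times V_C)/W_0$ by a finite
group, where $\bT_0$ is a maximal torus of a simply connected semisimple group
with Weyl group $W_0$. All further actions are composed of central translations,
diagram automorphisms and Frobenius maps.

Represent a point by $(s,\nu)$ with $\nu$ dominant, with stabiliser $W_J$. The
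$W_J$-orbit sums of the fundamental weights identify $\bT_0/W_J$ with
$\mathbb A^J\times\GG_m^{S\setminus J}$, where $S$ is the set of simple roots.
Together with the values of the simple roots on $\nu$, they give
$$(\bT_0\times V_C)/W_0\cong\bigl(\{0\}\sqcup(\GG_m\times\RR_{\ge0})\bigr)^S,$$
and all actions are monomial. Outside the origin, subtract the smallest real
coordinate present from the others. This splits off a factor $\RR_{\ge0}$ with
trivial action, so only the origin contributes.
\end{proof}

Let $\bG$ be connected with connected centre, with $p$ good, and let $\bT^*$ be
a maximal torus of the dual group. For a root system $\Phi$ let $\Uch(\Phi)$ be
the set of unipotent characters of the split group, graded by Lusztig's
$a$-function. Those of a twisted group correspond to the fixed points of the
twisting automorphism. Let $\cX$ be the set of Weyl group orbits of triples
$(s,\nu,\psi)$ with $s\in\bT^*$, $\nu\in V_{\bT^*}$ and
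$\psi\in\Uch(\Phi_{s,\nu})$, where $\Phi_{s,\nu}$ consists of the roots trivial
on $s$ and $\nu$. Jordan decomposition in the Levi subgroups \cite{Lu84} gives
$\cE(\bG^F)\cong\cX^F$. This is compatible with central characters, linear
characters and automorphisms (see \cite[Thms~4.5.11, 4.7.1]{GM} and
\cite[Thm.~3.1]{CS13}).

Define polynomials $\rho_\Phi$ recursively by
$$\sum_{\psi\in\Uch(\Phi)}y^{a(\psi)}=\sum_\Psi\rho_\Psi,$$
where $\Psi$ runs over the classes of parabolic subsystems of $\Phi$. They are
multiplicative in $\Phi$, and $\rho_{A_n}=y^{n(n+1)/2}$. For irreducible $\Phi$
the defining identity respects diagram automorphisms, if these act trivially on
each $\rho_\Psi$. Indeed, the only characters moved are the degenerate ones in
type $D_n$, together with their triality images for $n=4$. These match the
classes of parabolic subsystems that are moved.

A \emph{flat} is a connected component $C$ of an intersection of kernels of
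roots in $\bT^*$. Let $\Phi_C$ be the set of roots trivial on $C$, and $N_C$ the
group induced on $C$ by the Weyl group. Parabolic subsystems of $\Phi_{s,\nu}$
correspond to flats with $(s,\nu)\in C\times V_C$. In type $A$, type $D_4$ and
the exceptional types, each $\Phi_C$ has at most one component not of type $A$.
In these types we thus have, equivariantly,
\begin{equation}   \label{eq:flats}
 \cX=\sum_C\rho_{\Phi_C}\cdot[C],
\end{equation}
where $C$ runs over the classes of flats.
\medskip

Let $\gamma$ be the graph automorphism of $\GL_n$ preserving the standard
pinning. Below, $\sigma$ is $1$, or $\gamma$, or (for $\eps=1$) a Frobenius map
preserving the pinning, some power of which is $F$.

\begin{thm}   \label{thm:A}
 Let $\tilde H$ be a direct product of groups $\GL_{n_i}^\eps(q)$, and let $H$
 be admissible with $\tilde H/H$ cyclic. Let $a$ act as $\sigma$ on each factor,
 followed by an inner automorphism of $\tilde H$ and multiplication by a linear
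 character. If $a$ normalises $H$, then $(H,\langle a\rangle)$ is balanced.
\end{thm}

\begin{proof}
By \eqref{eq:cliff} and the remarks following it we may assume that
$\tilde H=\GL_n^\eps(q)$. The groups $R_e$ with $e\ne0$ are of the same kind,
with smaller factors. By induction it suffices to prove $(*)$.

A class of flats is given by a Levi subgroup, with $n_j>0$ blocks of size $k_j$,
say, where $k_1<\dots<k_r$. Then $[C]=\prod_j(\GG_m\times\RR)^{n_j}/S_{n_j}$.
Multiply the coordinates in the $j$th factor to obtain $d_j\in\GG_m\times\RR$.
By Lemma~\ref{lem:refl} we may replace $[C]$ by its image
$(\GG_m\times\RR)^r$. A linear character $\mu$ multiplies $d_j$ by $\mu^{n_j}$,
and the central character is given by $\prod d_j^{k_j}$.

Let $e$ have parts $i_j=n_j+\dots+n_r$ with multiplicities $m_j=k_j-k_{j-1}$,
where $k_0=0$. Then $\rho_{\Phi_C}=y^{b(e)}$ and $\bR_e=\prod\GL_{m_j}$. So $e$
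contributes to $\cW(\tilde H)$ the $F$-fixed points of $(\GG_m\times\RR)^r$, with
coordinates $\xi_j$ say. Here $\mu$ multiplies $\xi_j$ by $\mu^{i_j}$, and the
central character is given by $\prod\xi_j^{m_j}$. The substitution
$\xi_j=d_j\cdots d_r$ identifies the two sets. This proves $(*)$ for $\tilde H$
and every $\Gamma$.

By \eqref{eq:cliff} it remains to compare the weights $c_w$, and we may assume
that $a$ has no inner part. We claim that $c_w=1$ on both sides, that is, $a$
fixes the points for $\ker\eta$ below $w$. We use Sp\"ath's theorem
\cite[Thm.~A]{Sp25}: for a simple group of simply connected type, each orbit of
diagonal automorphisms on the irreducible characters contains a character which
is fixed by all graph and field automorphisms stabilising the orbit, and which
extends to the semidirect product with them. For $w=(x,\chi)\in\cE(\tilde H)$
this yields a $\sigma$-stable constituent of $\chi$ on $\mathbf O^{p'}(M_x)$. It
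lies below a unique constituent on $M_x\cap\ker\eta$, which is then fixed.

For $w\in\cW(\tilde H)$, the order of $\eta$ divides all parts of $e$. The
points below $w$ correspond to the $\ker\eta$-classes inside the class of $e$.
So it suffices that this class has a $\sigma$-fixed element. For a Frobenius map
this follows from Lang's theorem. For $\sigma=\gamma$ and $\eta\ne1$ we have
$\eta^2=1$, so all parts are even, and we can take
$e\in\mathfrak{sp}_n(\FF_q)$.
\end{proof}

One non-cyclic group of automorphisms will occur later.

\begin{lem}   \label{lem:SL3}
 Let $L=\SL_3(q^2)$ and $E=\langle\gamma,\phi\rangle$, where $\phi$ is the field
 automorphism of order~$2$. Then $L\rtimes E$ is balanced.
\end{lem}

\begin{proof}
For $e\ne0$ the group $\bR_e^\circ$ is a torus, so only $(*)$ is needed. For $L$
and the cyclic subgroups of $E$ it was proved above. It also holds for $(L,E)$.
Indeed, each $E$-stable orbit of diagonal automorphisms has exactly one
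$E$-fixed point, and these orbits are counted at the level of $\GL_3(q^2)$.

It remains to see that all $E$-fixed points have trivial obstruction class. On
$\cE(L)$ the cocharacter is zero or regular. In the first case we apply
Sp\"ath's theorem. In the second we have a linear character and a split
extension. On $\cW(L)$ we have linear characters. Here $e$ can be chosen fixed by
the commuting maps $\phi$ and $\gamma t$, for some diagonal $t\in\SL_3(p)$.
\end{proof}

\section{Symplectic and Orthogonal Groups}   \label{sec:cl}

A character of a classical group of rank $n$ with $\chi(1)_p=q^a$ will be
recorded by $t^ny^a$. Put $t_k=t^ky^{k(k-1)/2}$.

Unipotent characters are labelled by symbols \cite[Ch.~4]{Lu84}. List the
entries of a symbol in decreasing order, after shifting indefinitely, and let
$g_1,g_2,\dots$ be the consecutive differences. These are non-negative integers
with $g_k+g_{k+1}\ge1$. For large $k$ the sequence agrees with
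$g^1=(1,0,1,0,\dots)$ in types $B$ and $C$, and with $g^0=(0,1,0,1,\dots)$ in
type $D$. By Lusztig's formulas for the rank and the $a$-value, the symbol is
recorded by $\prod t_k^{g_k-g_k^\delta}$. The $i$th entry is \emph{single} if
$g_{i-1},g_i>0$, where $g_0=\infty$. With $s(g)$ the number of single entries,
put
$$U_\delta(\alpha)=\sum_g\alpha^{s(g)}\prod_kt_k^{g_k-g_k^\delta}
  \qquad(\delta=0,1).$$
Then $\frac12U_1(2)$ counts the unipotent characters in type $B$ or $C$, and
$U_0(2)$ counts those of the full orthogonal groups $\GO_{2n}^\pm(q)$. Weighting
the latter by the sign $\pm$ gives $U_0(0)$, which counts the degenerate
symbols.

Given $c$, let $c_k=c$ for odd $k$ and $c_k=1$ for even $k$. Define
\begin{align*}
 A(\alpha,\beta,c)&=U_\delta(\alpha)\,U_{\delta'}(\beta)\prod_k(1-c_kt_k),\\
 B(\alpha,c)&=U_\delta(\alpha)\big|_{t_k\mapsto t_k^2}\prod_k(1+c_kt_k).
\end{align*}
We take $(\delta,\delta')=(1,0)$ for symplectic groups, and
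$\delta=\delta'\equiv\dim V\pmod 2$ for orthogonal groups $\GO(V)$. The series
$B$ is used only in the orthogonal case. We allow $c\ne1$ only if
$\alpha=\beta=0$.

If $e$ has a part of multiplicity $m$, then $\bR_e$ has a factor $\GO_m$ or
$\Sp_m$, and we call the part \emph{orthogonal} or \emph{symplectic}
accordingly. The orthogonal parts are the even ones in $\Sp_{2n}$ and the odd
ones in $\GO(V)$.

\begin{lem}   \label{lem:comb}
 Each of the series $A$ and $B$ equals $\sum_et^ny^{b(e)}\prod w_m$, up to an
 extra factor $\alpha$ or $\beta$ in the symplectic case, according as $e$ has
 an even or odd number of parts. The sum is over the Jordan types in all ranks
 $n$, the product is over the multiplicities $m$ of the orthogonal parts, and
 $$\begin{array}{c|cccc}
   &w_1&w_2&w_m\ (m\ge3\text{ odd})&w_m\ (m\ge4\text{ even})\\ \hline
  A&\alpha\beta&\alpha^2+\beta^2-c&2\alpha\beta&\alpha^2+\beta^2\\
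  B&\alpha&c&0&0
 \end{array}$$
\end{lem}

\begin{proof}
Let $\lambda_1\ge\lambda_2\ge\cdots$ be a Jordan type, padded with zeros. Let
$\tau_i=0$ on the orthogonal parts, and let $\tau_i$ be alternately $1,-1$ along
the symplectic parts. Put
$$G_k=1+\tfrac12(\lambda_k-\lambda_{k+1}-\tau_k+\tau_{k+1}).$$
This is a bijection onto the sequences of non-negative integers with
$G_k+G_{k+1}\ge2$ that eventually agree with $G^0=g^\delta+g^{\delta'}$. (They
are the differences in the symbols of \cite{Lu84b}.) Cut the index set into
\emph{runs} after each $k$ with $G_k\ge2$. A run is either a pair of equal
symplectic parts, joined by $G_k=0$, or a maximal string of equal orthogonal
parts, joined by ones.

The centraliser of $e$ has dimension
$\frac12\sum(2i-1)\lambda_i\pm\frac12\#\{i\mid\lambda_i\text{ odd}\}$, with $+$
in the symplectic case. Each pair contributes $-1$ to $\sum(i-1)\tau_i$.
Summation by parts now gives $\prod t_k^{G_k-G_k^0}=t^ny^{b(e)}$.

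Expand $A$ with $c=1$ as a sum over $(g,g',\varepsilon)$, where
$\varepsilon_k\in\{0,1\}$, and put $G=g+g'+\varepsilon$. Apart from the sign
$(-1)^{\sum\varepsilon_k}$, the weight of a term depends only on which $g_k$ and
$g'_k$ vanish. For $G_k\ge2$, the signed number of choices is $1$ for the pattern
$(+,+)$ and $0$ for the others. For $G_k=1$, the patterns $(+,0)$, $(0,+)$,
$(0,0)$ occur with signs $1,1,-1$. For $G_k=0$ only $(0,0)$ occurs. The
neighbours of $(0,0)$ must be $(+,+)$. So only the sequences $G$ described above
survive, and their weights are products over the runs.

A pair joined by $0$ has weight $1$. The other runs of length $1$ and $2$ have
weights $\alpha\beta$ and $\alpha^2+\beta^2-1$. In a longer run $(+,0)$ and
$(0,+)$ alternate in one of two ways, and only the two ends are single. This
gives the remaining $w_m$. In the symplectic case the infinite run of zeros has
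one permitted alternation, which gives the extra factor.

In $B$ the decomposition $G=2g+\varepsilon$ is unique, and no two consecutive
$G_k$ are at most $1$. So the runs have length $1$ or $2$, with the stated
weights. Finally, if $\alpha=\beta=0$, then in both series all runs have length
$2$ and start at odd $k$, which accounts for $c$.
\end{proof}

Let $\eta$ be the quadratic character of $\FF_q^\times$, and let $\theta$ be
$\eta$ composed with the spinor norm. Extend the type $\eps(V)=\pm1$ of
even-dimensional quadratic spaces to a character of the Witt group. It takes
opposite values on the two spaces of any positive dimension. Let
$\mathrm{Cl}(V)$ be the finite Clifford group, a central extension of $\GO(V)$
by $\FF_q^\times$. We ignore its scalar cocharacters, which only contribute a
sign. Fix a character $\lambda$ of $\FF_q^\times$ with $\lambda(-1)=-1$. We
consider six counts on $\cY=\cD,\cE,\cW$:
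\begin{itemize}
 \item[(a)--(d)] $\kappa(\cY(\GO(V));\,\cdot\,)$ for $1$, $\det$, $\theta$ and
  $\theta|\det$, respectively, with $z=\pm1$;
 \item[(e)] the integral over the $\langle\det\rangle$-orbits of points of
  $\cY(\mathrm{Cl}(V))$ above $\lambda$;
 \item[(f)] the integral over those orbits in (e) that are $\theta$-stable.
\end{itemize}

\begin{thm}   \label{thm:cl}
 The groups $\Sp_{2n}(q)$ and $\Spin(V)$ are balanced. So are the pairs
 $(\Spin(V),\langle a\rangle)$, where $a$ is a diagonal automorphism and
 $\dim V$ is odd, or $a$ is induced by a reflection.
\end{thm}

\begin{proof}
We show by induction on the dimension that $\Sp_{2n}(q)$ is balanced and that
the counts (a)--(f) on $\cD$ are constant in $X$.

We sum each count over the two spaces $V$ of a given dimension, either plainly
or with the sign $\eps(V)$. The two sums determine both terms. For $z=-1$, and
in (c) and (d), only the space with $\theta(-1)=1$ contributes, so there the
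plain sum suffices.

A rational nilpotent class is a Jordan type together with a quadratic space
$V_i$ of dimension $m_i$ for each orthogonal part $i$. Then $R_e$ is the product
of the $\GO(V_i)$ and of symplectic groups. In the orthogonal case $V$ is Witt
equivalent to $\perp V_i$. The restriction of $\theta$ to $\GO(V_i)$ is $\theta$
or $\theta\det$, and these are interchanged by rescaling the form. In
$\mathrm{Cl}(V)$ we get the $\mathbb Z/2$-graded central product of the
$\mathrm{Cl}(V_i)$. The orbits in (e) are the irreducible graded modules up to
parity shift, and these are multiplicative for graded products. So all our sums
are multiplicative over the parts.

It therefore suffices to prove $(*)$ for these sums. Its right-hand side is
$\sum t^ny^{b(e)}\prod w_m$, where $w_m$ is the corresponding sum over $\cD_0$
in dimension $m$. We claim that the $w_m$ and the left-hand sides are as follows.
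$$\begin{array}{ll|cccc|l}
 &\text{sum}&w_1&w_2&w_{3},w_5,\dots&w_4,w_6,\dots&\text{series for }\cE\\
 \hline
 \text{(a)}&\text{plain}&4&7&8&8&A(2,2,1)\\
 \text{(a)}&z=-1&0&3&0&4&A(2,0,1)\\
 \text{(a), (b)}&\text{signed}&0&-q&0&0&A(0,0,q)\\
 \text{(b)}&z=\pm1&0&-1&0&0&A(0,0,1)\\
 \text{(c), (e), (f)}&\text{plain}&2&1&0&0&B(2,1)\\
 \text{(c)}&z=-1&0&\eta(2)&0&0&B(0,\eta(2))\\
 \text{(d)}&\text{plain}&0&-1&0&0&B(0,-1)\\
 \text{(d)}&z=-1&0&-\eta(2)&0&0&B(0,-\eta(2))\\
 \text{(e)}&\text{signed}&0&-q&0&0&B(0,-q)\\
 \text{(f)}&\text{signed}&0&-\eta(-1)&0&0&B(0,-\eta(-1))
\end{array}$$
For $\Sp_{2n}(q)$ the series are half those in the first two rows. Given this
claim, Lemma~\ref{lem:comb} proves $(*)$. (If $\beta=0$, only Jordan types with
an even number of parts contribute.)

For $m\ne2$ the number $w_m$ counts characters of $\GO(V)/\Omega(V)$, or of the
abelian group $\mathrm{Cl}(V)$ when $m=1$. For $m=2$ we have the dihedral groups
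of order $2(q\mp1)$, or their Clifford groups. For the split plane there is also
one ray, which subtracts the characters of the torus. Thus in (a) the two planes
give $3-\frac{q-1}2$ and $3+\frac{q+1}2$, and in (e) they give $-\frac{q-1}2$
and $\frac{q+1}2$. In (b) we omit the linear characters of the dihedral groups.
In (c) and (d) there is a single point, induced from a character of order~$4$ of
the torus. In (f) there is a single point, for the plane with $\theta(-1)=-1$.

We turn to $\cE$. On a cell of dimension $j$ the group $M_x$ is the product of
$j$ general linear groups and one group of the original kind. So the series for
$\cE$ is the series of irreducible characters divided by the one for the groups
$\GL_n(q)$. A function from the closed points of a curve to partitions is the
same as a sequence of effective divisors $\Delta_k$, where $\Delta_k$ lists the
columns of length $k$. It is recorded by $\prod t_k^{\deg\Delta_k}$. Hence the
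series for the $\GL_n(q)$ is $\prod_k(1-t_k)/(1-qt_k)$. In (c), (d) and (f) we
replace $t_k$ by $t_k^2$, and for $z=-1$ the factors with odd $k$ become~$1$.

For the irreducible characters we use Lusztig's parametrisation
\cite[Prop.~5.1]{Lu88}. The characters attached to a rational semisimple class
$s$ of the dual group and a unipotent character $\psi$ of
$\mathbf C^\circ(s)^F$ form one orbit of diagonal automorphisms. Its length is
the order of the stabiliser of $\psi$ in
$(\mathbf C(s)/\mathbf C^\circ(s))^F$.
\smallskip

\emph{Cases {\rm(a)}, {\rm(b)} and $\Sp_{2n}(q)$.} A character is given by
unipotent characters $\psi_\pm$ for the eigenvalues $\pm1$ of $s$, and divisors
$\Delta_k$ on the line with coordinate $u=\omega+\omega^{-1}\ne\pm2$, where
$\omega$ runs over the other eigenvalues. It is fixed by $\det$ exactly when
both $\psi_\pm$ are degenerate or empty. The divisors give the factor
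$(1-t_k)^2/(1-qt_k)$.

In even dimension, $\eps(V)$ is the product of the types of the two eigenspaces
and the values $\eta(u^2-4)^k$ on the $\Delta_k$. The central character at $-1$
is $\theta(s)$. This is the product of $\theta(-1)$ on the $(-1)$-eigenspace and
the values $\eta(u+2)^k$. For odd $k$, either weight turns the factor into the
$L$-polynomial $1-t_k$. This gives the first four rows. For $\dim V$ odd all but
the first are zero, since $\GO(V)=\SO(V)\times\{\pm1\}$.
\smallskip

\emph{Cases {\rm(c)} and {\rm(d)}.} Multiplication by $\theta$ replaces $s$ by
$-s$. So the $\Delta_k$ must be invariant under $u\mapsto-u$, and $\psi_\pm$
must have the same unordered symbol. Invariant divisors give the factor
$$\frac{(1-t_k^2)^2}{(1-t_k)(1-qt_k^2)},\qquad\text{or}\qquad
  \frac{1-t_k^2}{1-\eta(2)t_k}\quad\text{when weighted by }\eta(u+2).$$
For $\dim V$ odd this settles the case, since $\SO(V)$ has connected centre.

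Let $\dim V=2n$. A non-degenerate symbol gives two characters of $\SO(V)$. By
Lusztig's result four characters of $\Omega(V)$ lie below them, so both are
$\theta$-fixed. Each of their four extensions to $\GO(V)$ is fixed by exactly
one of $\theta$ and $\theta\det$. A similitude interchanges these two
characters, so two extensions are $\theta$-fixed. This gives $U_0(2)$ in the
variables $t_k^2$, and $U_0(0)$ for $z=-1$.

A degenerate symbol gives one character, fixed by $\theta$ and $\det$. Its
weight in (d) is the determinant of an isometry carrying its label to the label
for $-s$. Apart from the eigenspaces for $\pm\sqrt{-1}$, whose dimension is
congruent to $n$ modulo~$2$, such an isometry exchanges subspaces of even
dimension. So the weight is $(-1)^n$.
\smallskip

\emph{Cases {\rm(e)} and {\rm(f)}.} Now $s$ is a similitude with a fixed
non-square multiplier $\mu$. The divisors lie on the line
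$u=\omega+\mu\omega^{-1}$ with $u^2\ne4\mu$. The eigenvalues $\pm\sqrt\mu$ give
one classical group over $\FF_{q^2}$, hence one symbol. In odd dimension the even
Clifford group has connected centre, and each label gives one point. In even
dimension a non-degenerate symbol gives two rational classes with orbits of
length~$2$. Reflections act freely on these four characters, as they change the
central character, so we get two points. A degenerate symbol gives one. In all
cases we obtain $U_\delta(2)$ in the variables $t_k^2$, and $U_\delta(0)$ for
the signed sum. The divisors give $(1-t_k^2)/(1-qt_k)$, or $1-t_k$ when weighted
by $\eta(u^2-4\mu)$. This is (e).

A point is $\theta$-stable if and only if its divisors are invariant under
$u\mapsto-u$. This needs an argument only for a non-degenerate symbol in even
dimension. If $\theta(-1)=1$, then the orbit for $\Spin(V)$ has length $4$, and
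we conclude as in (c). Otherwise the even Clifford group is the product of
$\Spin(V)$ and its centre. The condition is then that a reflection fixes both
characters of $\Spin(V)$ in a stable orbit of length $2$, and this holds by
Sp\"ath's theorem. So the factors are those in (c), except that in the signed
sum the point $u=0$ has weight $\eta(-\mu)=-\eta(-1)$. This is (f), and the
claim is proved.
\smallskip

Now apply \eqref{eq:cliff} to $\Omega(V)<\SO(V)<\GO(V)$. By (a)--(d),
$\Omega(V)$ is balanced. For the even Clifford group above $\lambda$, the total
count is once or twice (e), and the $\theta$-fixed count is zero, once or twice
(f). By \eqref{eq:cliff} the count for $\Spin(V)$ above $\lambda|_{\{\pm1\}}$ is
constant. If two central characters of $\Spin(V)$ are involved, a reflection
interchanges them. Hence $\Spin(V)$ is balanced.

The assertion on diagonal automorphisms follows from \eqref{eq:up}. For a
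reflection $a$ we may assume that $\dim V$ is even. The group
$\Omega(V)\langle a\rangle$ is the kernel of $\theta$ or $\theta\det$, so
\eqref{eq:cliff} and \eqref{eq:up} deal with the characters of $\Omega(V)$. The
count of the remaining $a$-fixed points is zero if $\theta(-1)=1$, and is (f)
otherwise.
\end{proof}

\section{Exceptional Groups}   \label{sec:exc}

Here we use the tables of unipotent characters and nilpotent classes in
\cite[Ch.~13]{Ca85}, the classification of the subsystems $\Phi_C$ in
\cite{So98}, and the groups $\bR_e$ with their isogeny types from
\cite{Al05} (see also \cite[Ch.~22]{LS12}). The latter do not depend on the good
characteristic \cite{Mc08}.

\begin{thm}   \label{thm:exc}
 Let $G$ be simply connected of type $G_2$, $\tw3D_4$, $F_4$, $E_6$,
 $\tw2E_6$, $E_7$ or $E_8$, with $p$ good. Then $G$ is balanced. For $p>3$ the
 pair $(G,\langle\sigma\rangle)$ is balanced when $\sigma$ is the graph
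 automorphism of $E_6$ or $\tw2E_6$, triality of $D_4$ or $\tw3D_4$, or the
 field automorphism of order $2$ of $G_2(q^2)$.
\end{thm}

\begin{proof}
\emph{The groups $R_e$.} We argue by induction on $\dim\bG$. Let $e\ne0$, and
let $A(e)$ be the component group of its centraliser in the adjoint group. By
\eqref{eq:up} we have to show that the groups $R_e$ formed in $G$ and in
$G\langle\sigma\rangle$ are balanced. If $\bR_e^\circ$ is not a torus, then
$A(e)\le S_3$. The tables show the following. Factors of type $C_3$, $C_4$,
$D_6$ or $E_7$ occur only with $\bR_e^\circ$ simply connected and $A(e)=1$.
Factors of type $D_4$ or $E_6$ occur only in $\Spin_8\rtimes S_3$ and $E_6.2$.
If $A(e)$ permutes the factors non-trivially, then $\bR_e^\circ$ is simply
connected, with factors of type $A_1$, $A_2$ or $G_2$. If $\bR_e^\circ$ is not
simply connected semisimple, then its factors have type $A_1$, $A_2$, $B_2$ or
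$B_3$, except for the class $A_2+A_1$ in $E_7$.

So Lemma~\ref{lem:factors} applies, by Theorems~\ref{thm:A} and~\ref{thm:cl} and
induction, with two exceptions. For $A_2+A_1$ in $E_7$ we have
$$\bR_e^\circ=\{(g,t)\in\GL_4\times\GL_1\mid t^2\det g=1\},$$
extended by a graph automorphism. This is covered by Theorem~\ref{thm:A} and
\eqref{eq:up}. For $A_2$ in $E_6\langle\sigma\rangle$, one rational form is an
extension of $\SL_3(q^2)$ by $\langle\gamma,\phi\rangle$. It splits, as the
centre has odd order, and Lemma~\ref{lem:SL3} applies. It remains to prove $(*)$.
\smallskip

\emph{Passage to connected centre.} Let $\bG^*$ be the simply connected group of
the dual type, with centre $Z^*$. Apply \eqref{eq:cliff} to a regular embedding
of $\bG$, with a fixed central character. This reduces $(*)$ for $\Gamma=1$ to
counts of fixed points on the set $\cX$ for $\bG^*$. In these counts $F$ may be
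composed with a translation from $Z^*$, and $\Gamma$ is a subgroup of $Z^{*F}$.

A graph automorphism $\sigma$ as in the statement has no non-trivial fixed
points on $Z^*$. Hence each $\sigma$-stable orbit of diagonal automorphisms, or
of linear characters of the adjoint group, contains exactly one fixed point. So
for $\Gamma=\langle\sigma\rangle$ we may use the adjoint group.

We treat all these cases at once, by writing both sides in terms of four sets: a
point $1$, and
$$\zeta=Z^*,\qquad u=\GG_m\times\RR,\qquad v=(\GG_m\times\RR)^2/\{\pm1\}.$$
The set $u$ occurs only in type $E_6$. There $Z^*$ acts on it by non-trivial
translations, and the graph automorphism by inversion. The set $v$ occurs in
type $E_7$, where $Z^*$ acts by a non-trivial translation, and in type $D_4$,
where triality acts by a rotation. In type $D_4$ either $F$ or $\Gamma$ involves
triality, so there we omit all terms that it moves.
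\smallskip

\emph{The left-hand side.} The recursion of Section~\ref{sec:A} gives
\begin{align*}
 \rho_{B_2}&=2y+y^4,\qquad \rho_{B_3}=\rho_{C_3}=3y^4+y^9,\qquad
   \rho_{B_4}=3y^6+3y^9+y^{16},\\
 \rho_{D_4}&=2y^3+y^7+y^{12},\qquad \rho_{D_5}=2y^7+y^{13}+y^{20},\\
 \rho_{D_6}&=3y^{10}+2y^{13}+y^{16}+y^{21}+y^{30},\\
 \rho_{D_7}&=2y^{12}+3y^{16}+2y^{21}+y^{24}+y^{31}+y^{42},\\
 \rho_{D_8}&=2y^{13}+3y^{18}+3y^{21}+3y^{24}+y^{29}+2y^{31}+y^{34}+y^{43}
   +y^{56},\\
 \rho_{E_6}&=3y^7+3y^{15}+y^{25}+y^{36},\\
 \rho_{E_7}&=3y^{11}+6y^{16}+y^{22}+3y^{25}+3y^{30}+y^{37}+y^{46}+y^{63}.
\end{align*}
Up to conjugacy and translation by $Z^*$, the flats correspond to the classes of
parabolic subsystems and to the following further subsystems.
\begin{itemize}
 \item[$G_2$:] $A_1^2$, $A_2$.
 \item[$D_4$:] $A_1^4$.
 \item[$F_4$:] $A_1^2$, $A_1^3$, $A_2^2$, $A_3$, $A_3A_1$, $B_2A_1$, $C_3A_1$,
  $B_4$.
 \item[$E_6$:] $A_1^4$, $A_3A_1^2$, $A_2^3$, $A_5A_1$.
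 \item[$E_7$:] those for $E_6$, and $A_1^5$, $A_3A_1^3$, $A_3^2$, $D_4A_1^2$,
  $A_3^2A_1$, $A_5A_2$, $A_7$, $D_6A_1$.
 \item[$E_8$:] those for $E_7$, and $A_2A_1^4$, $A_2^3A_1$, $A_3A_2A_1^2$,
  $A_5A_1^2$, $D_4A_3$, $D_5A_1^2$, $A_4^2$, $A_5A_2A_1$, $A_7A_1$, $A_8$,
  $D_5A_3$, $D_8$, $E_6A_2$, $E_7A_1$.
\end{itemize}
A class of flats moved by $Z^*$ contributes a factor $\zeta$. In $E_6$ this
happens for $A_2^2$, $A_2^2A_1$, $A_5$, $A_5A_1$ and $E_6$. In $E_7$ it happens
for $A_3A_1^3$, $A_5A_2$, $D_6A_1$ and the twelve classes of parabolic
subsystems containing $(A_1^3)''$.

Up to conjugacy and translation by $Z^*$, a flat is
$C=s_0\mathbf Z^\circ(\bM)$, where $\bM$ is a Levi subgroup of $\bG^*$ and $s_0$
is given by a vertex of the alcove of $[\bM,\bM]$. The vertex can be chosen
fixed by all diagram automorphisms. So $N_C$ contains the relative Weyl group of
$\bM$, acting with fixed point $s_0$. If $f$ is regular nilpotent for $\bM$,
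then $\mathbf Z^\circ(\bM)$ is a maximal torus of $\bR_f$, and this relative
Weyl group is the Weyl group of $\bR_f$. By Lemma~\ref{lem:refl} we may factor
out the part of the torus in $[\bR_f^\circ,\bR_f^\circ]$. If an inverted torus
of rank one remains, we apply the lemma once more.

Thus $[C]$ may be replaced by a point, with the following exceptions. In $E_6$
we get $u$ when $\bM$ has type $A_1^2$, $A_2A_1$, $A_2A_1^2$, $A_3$, $A_3A_1$,
$A_4$, $A_4A_1$ or $D_5$. (The last case includes the flat $A_3A_1^2$.) We get
$v$ for $A_4A_1$ in $E_7$ and for $A_2$ in $D_4$. This determines all terms of
\eqref{eq:flats}.
\smallskip

\emph{The right-hand side.} Fix a geometric nilpotent class, and now form
$\bR_e$ in the adjoint group. Let $\hat S$ be the centre of the group dual to
$\bR_e^\circ$. For a finite group $A$ let $\mathcal M(A)$ be the set of classes
of pairs $(g,\varphi)$ with $\varphi\in\Irr(\mathbf C_A(g))$. It has $1,4,8,21,39$
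elements for $A=S_1,\dots,S_5$.

The rational forms of $e$ correspond to the classes of $A(e)$. The characters of
$\bR_e^{\circ F}$ trivial on unipotent elements correspond to $\hat S^F$. They
extend to their stabilisers, since $A(e)\le S_3$ unless $\hat S=1$. So $e$
contributes the $F$-fixed $A(e)$-orbits of triples $(\xi,\nu,m)$ with
$\xi\in\hat S$, $\nu\in V_{\hat S^\circ}$ and
$m\in\mathcal M(A(e)_{\xi,\nu})$. The group $Z^*$ acts through its natural map
to $\hat S$. (In types $E_6$ and $E_7$, if this map is trivial, then the centre
is a direct factor of the reductive centraliser in the simply connected group.)

If $\bR_e^\circ$ is simply connected semisimple, the contribution is
$|\mathcal M(A(e))|$. The other classes are listed below. When $\hat S$ is a
torus, we have used Lemma~\ref{lem:refl} and added the extra elements of
$\mathcal M$ over the points with non-trivial stabiliser.
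\begin{center}
\begin{tabular}{l|l|p{9.2cm}}
 &contribution&classes\\ \hline
 $D_4$&$v+3$&$A_2$ (the other five stable classes give $1$)\\ \hline
 $F_4$&$2$&$A_1+\tilde A_1$, $B_3$\\ \hline
 $E_6$&$\zeta\,|\mathcal M(A(e))|$&$0$, $A_1$, $3A_1$, $A_2$, $D_4$\\
  &$u$&$2A_1$, $A_2+A_1$, $A_2+2A_1$, $A_3$, $A_3+A_1$, $A_4$, $A_4+A_1$,
   $D_5(a_1)$, $D_5$\\
  &$1+3u+4\zeta$&$D_4(a_1)$\\ \hline
 $E_7$&$\zeta\,|\mathcal M(A(e))|$&$0$, $A_1$, $2A_1$, $(3A_1)'$, $A_2$,
   $2A_2$, $A_3$, $2A_2+A_1$, $(A_3+A_1)'$, $D_4(a_1)$, $D_4$, $A_4+A_2$,
   $(A_5)'$, $E_6(a_3)$, $D_5$, $A_6$, $E_6$\\
  &$2\zeta$&$A_2+2A_1$\\
  &$2$&$A_3+A_2+A_1$, $D_5(a_1)+A_1$\\
  &$1+3\zeta$&$A_2+A_1$, $A_3+A_2$, $A_4$, $D_5(a_1)$, $E_6(a_1)$\\
  &$v+6\zeta$&$A_4+A_1$\\ \hline
 $E_8$&$2$&$A_2+2A_1$, $A_3+A_2+A_1$, $A_4+A_2$, $D_5(a_1)+A_1$, $A_6$\\
  &$5$&$D_4(a_1)+A_2$\\
  &$7$&$A_3+A_2$, $A_4+A_1$, $A_4+2A_1$, $D_5+A_2$, $D_7(a_2)$,
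   $E_6(a_1)+A_1$, $D_7(a_1)$
\end{tabular}
\end{center}
\smallskip

\emph{Comparison.} Multiply these contributions by $y^{b(e)}$ and add, and add
up the terms of \eqref{eq:flats}. In each type both sums give the expression
below. Here $\mathcal U=\sum_{\psi\in\Uch(\Phi)}y^{a(\psi)}$ for the full root
system. On the left $\mathcal U$ is the sum over the parabolic subsystems. On
the right it is the sum over the special classes of $y^{b(e)}$ times the size of
the family.
\begin{align*}
 G_2:\quad&\mathcal U+y^2+y^3,\\
 D_4:\quad&1+y+(v+3)y^3+y^4+y^7+y^{12},\\
 F_4:\quad&\mathcal U+3y^2+y^3+4y^5+5y^6+y^7+3y^9+y^{10}+y^{16},\\
 E_6:\quad&1+y+4y^3+y^4+y^7+y^9+y^{12}\\
   &+\zeta(y^6+4y^7+4y^{15}+y^{16}+y^{25}+y^{36})\\
   &+u(y^2+y^4+y^5+y^6+3y^7+y^8+y^{10}+y^{11}+y^{13}+y^{20}),\\
 E_7:\quad&1+y+y^2+4y^3+2y^4+4y^5+2y^6+8y^7+y^8+3y^9+y^{10}+vy^{11}\\
   &+2y^{12}+3y^{13}+y^{14}+4y^{15}+y^{16}+y^{20}+y^{21}+y^{25}+y^{28}+y^{36}\\
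   &+\zeta(y^3+3y^4+y^6+y^7+4y^8+y^9+4y^{10}+6y^{11}+3y^{13}+3y^{14}\\
   &\qquad+y^{15}+8y^{16}+y^{17}+y^{18}+2y^{21}+2y^{22}+3y^{25}+4y^{30}\\
   &\qquad+y^{31}+y^{37}+y^{46}+y^{63}),\\
 E_8:\quad&\mathcal U+y^4+3y^5+y^7+y^8+7y^9+4y^{10}+4y^{11}+4y^{12}+6y^{13}\\
   &+3y^{14}+y^{15}+y^{16}+8y^{17}+8y^{18}+2y^{19}+y^{20}+3y^{21}+2y^{22}\\
   &+y^{23}+3y^{24}+4y^{26}+2y^{28}+2y^{29}+6y^{31}+y^{34}+y^{36}+y^{38}\\
   &+y^{39}+y^{43}+y^{47}+y^{56}+y^{64}.
\end{align*}
This proves $(*)$ in all cases.
\end{proof}

Theorems~\ref{thm:A}, \ref{thm:cl} and~\ref{thm:exc} show that $G$ is balanced
in every type. Since $\mathbf Z(G)$ is a $p'$-group, the blocks of a central
quotient are blocks of $G$ with the same alternating sums. The proof of
Theorem~A is complete.

\begin{thebibliography}{99}

\bibitem{Al05} A. V. Alekseevskii, Component groups of the centralizers of
 unipotent elements in semisimple algebraic groups. \emph{Amer. Math. Soc.
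 Transl. Ser. 2} {\bf213} (2005).

\bibitem{AHH} J. An, F. Himstedt, S. Huang, Uno's invariant conjecture for
 Steinberg's triality groups in defining characteristic. \emph{J. Algebra}
 {\bf316} (2007).

\bibitem{Bi} K. A. Bird, Dade's ordinary conjecture for the finite special
 unitary groups. Preprint.

\bibitem{CS13} M. Cabanes, B. Sp\"ath, Equivariance and extendibility in finite
 reductive groups with connected center. \emph{Math. Z.} {\bf275} (2013).

\bibitem{Ca85} R. W. Carter, \emph{Finite Groups of Lie Type}. Wiley, 1985.

\bibitem{Da92} E. C. Dade, Counting characters in blocks, I. \emph{Invent.
 Math.} {\bf109} (1992).

\bibitem{GM} M. Geck, G. Malle, \emph{The Character Theory of Finite Groups of
 Lie Type}. Cambridge University Press, 2020.

\bibitem{GGS} R. Gomez, D. Gourevitch, S. Sahi, Generalized and degenerate
 Whittaker models. \emph{Compos. Math.} {\bf153} (2017).

\bibitem{Hu05} S. Huang, Dade's invariant conjecture for the Chevalley groups of
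 type $G_2$ in the defining characteristic. \emph{J. Algebra} {\bf292} (2005).

\bibitem{Hum} J. E. Humphreys, Defect groups for finite groups of Lie type.
 \emph{Math. Z.} {\bf119} (1971).

\bibitem{Ja04} J. C. Jantzen, Nilpotent orbits in representation theory. In:
 \emph{Lie Theory}, Progr. Math. 228, Birkh\"auser, 2004.

\bibitem{Ka86} N. Kawanaka, Generalized Gelfand--Graev representations of
 exceptional simple algebraic groups over a finite field, I. \emph{Invent.
 Math.} {\bf84} (1986).

\bibitem{KM13} R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height
 zero conjecture. \emph{Ann. of Math.} {\bf178} (2013).

\bibitem{KR89} R. Kn\"orr, G. R. Robinson, Some remarks on a conjecture of
 Alperin. \emph{J. London Math. Soc.} {\bf39} (1989).

\bibitem{Ku99} C. Ku, \emph{Dade's ordinary conjecture for the finite unitary
 groups in the defining characteristic}. Thesis, Caltech, 1999.

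\bibitem{LS12} M. W. Liebeck, G. M. Seitz, \emph{Unipotent and Nilpotent Classes
 in Simple Algebraic Groups and Lie Algebras}. Amer. Math. Soc., 2012.

\bibitem{Lu84} G. Lusztig, \emph{Characters of Reductive Groups over a Finite
 Field}. Princeton University Press, 1984.

\bibitem{Lu84b} G. Lusztig, Intersection cohomology complexes on a reductive
 group. \emph{Invent. Math.} {\bf75} (1984).

\bibitem{Lu88} G. Lusztig, On the representations of reductive groups with
 disconnected centre. \emph{Ast\'erisque} {\bf168} (1988).

\bibitem{MN21} G. Malle, G. Navarro, Brauer's Height Zero Conjecture for
 principal blocks. \emph{J. reine angew. Math.} {\bf778} (2021).

\bibitem{MNST} G. Malle, G. Navarro, A. A. Schaeffer Fry, P. H. Tiep, Brauer's
 Height Zero Conjecture. \emph{Ann. of Math.} {\bf200} (2024).

\bibitem{Mc08} G. J. McNinch, The centralizer of a nilpotent section.
 \emph{Nagoya Math. J.} {\bf190} (2008).

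\bibitem{MP94} A. Moy, G. Prasad, Unrefined minimal $K$-types for $p$-adic
 groups. \emph{Invent. Math.} {\bf116} (1994).

\bibitem{Na18} G. Navarro, \emph{Character Theory and the McKay Conjecture}.
 Cambridge University Press, 2018.

\bibitem{OU96} J. B. Olsson, K. Uno, Dade's conjecture for general linear groups
 in the defining characteristic. \emph{Proc. London Math. Soc.} {\bf72} (1996).

\bibitem{OAI} OpenAI, The Blockwise Alperin Weight Conjecture. Preprint, 2026,
 \texttt{github.com/openai/math}.

\bibitem{Ru25} L. Ruhstorfer, The Alperin--McKay and Brauer's Height Zero
 Conjecture for the prime 2. \emph{Ann. of Math.} {\bf201} (2025).

\bibitem{So98} E. Sommers, A generalization of the Bala--Carter theorem for
 nilpotent orbits. \emph{Internat. Math. Res. Notices} (1998), no.~11.

\bibitem{Sp17} B. Sp\"ath, A reduction theorem for Dade's projective conjecture.
 \emph{J. Eur. Math. Soc.} {\bf19} (2017).

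\bibitem{Sp25} B. Sp\"ath, Extensions of characters in type D and the inductive
 McKay condition, II. \emph{Invent. Math.} {\bf242} (2025).

\bibitem{Su99} H. Sukizaki, Dade's conjecture for special linear groups in the
 defining characteristic. \emph{J. Algebra} {\bf220} (1999).

\end{thebibliography}

\end{document}
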